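\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dimP}{\dim_{\mathrm P}}
\newcommand{\vre}{\varepsilon}
\newcommand{\vv}{\mathbf{v}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title[Binary quadratic forms and entropy]{The dimension of the set of values of a binary quadratic form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hausdorff dimension of the closure of $Q(\Z^2)$ for every indefinite binary quadratic form $Q$. The formula follows from a projection theorem with no exceptional directions, valid for every ergodic measure of the geodesic flow on a hyperbolic surface of finite area. The same theorem gives $\dim(A+B)=\min\{1,\dim A+\dim B\}$ for any two compact sets of irrationals which are invariant under the Gauss map.
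\end{abstract}

\maketitle

\section{Introduction}

The solution of the Oppenheim conjecture \cite{Ma, DM} leaves only two possibilities for the values of an indefinite form in three or more variables.

\begin{thm}[Margulis, Dani--Margulis]\label{opp}
If $Q$ is a real nondegenerate indefinite quadratic form in $n\ge 3$ variables, then $Q(\Z^n)$ is either discrete or dense in $\R$.
\end{thm}

Binary forms behave very differently. After an integral change of variables, an indefinite binary form can be written as
\begin{equation}\label{form}
Q(p,q)=c\,(p-\alpha q)(p-\beta q),\qquad c\neq0,\quad \alpha\ne\beta .
\end{equation}
If $\alpha$ and $\beta$ are badly approximable, its values have a gap at zero. Kleinbock and Weiss \cite{KW} proved much more: given a countable set $A\subset\R$, the forms for which the closure of $Q(\Z^2\smallsetminus\{0\})$ misses $A$ make up a set of full Hausdorff dimension. In particular, this closure is often nowhere dense. Their game-theoretic approach has since been extended to general homogeneous spaces \cite{AGK, Wu}. In the other direction, Lekkerkerker \cite{Lek} showed that for irrational $\lambda$, the accumulation points of the values of $p^2-\lambda^2q^2$ form a discrete set only when $\lambda$ is quadratic.

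These results do not say how large the closure of $Q(\Z^2)$ is for a given form. Our aim is to determine its dimension for every $Q$. We write $\dim$ for Hausdorff dimension and $\dimP$ for packing dimension. Let $T(x)=1/x \bmod 1$ be the Gauss map. For a badly approximable $\alpha$ put
$$
d(\alpha)=\dim\overline{\{T^n(\alpha\bmod 1):n\ge0\}} .
$$
By convention, $d(\alpha)=0$ if $\alpha$ is rational, and $d(\alpha)=1$ if $\alpha$ is irrational and not badly approximable.

\begin{thm}\label{values}
For every form $Q$ as in \eqref{form},
$$
\dim\overline{Q(\Z^2)}=\dimP\overline{Q(\Z^2)}=\min\big\{1,\ 2\max\{d(\alpha),d(\beta)\}\big\}.
$$
\end{thm}

The substance of the theorem is the lower bound in the badly approximable case. It says that no choice of partial quotients, however carefully designed, can make the values cluster more than the complexity of the continued fraction requires. Parametrizing forms up to scaling by the pairs $(\alpha,\beta)$, we obtain:

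\begin{cor}\label{spectrum}
For $0\le s<1$, the set of pairs $(\alpha,\beta)$ for which $\dim\overline{Q(\Z^2)}\le s$ has Hausdorff dimension $s$.
\end{cor}

So in the two-dimensional family of forms found in \cite{KW}, the closure of the values has dimension one outside a subfamily of dimension at most one. We do not know whether the closure always has positive Lebesgue measure when $d(\alpha)>1/2$. Our methods only detect dimension.

The second result is an analogue for continued fractions of Furstenberg's conjecture on sums of $\times2$- and $\times3$-invariant sets, which was proved by Hochman and Shmerkin \cite{HS}. Here, however, both sets are invariant under the same map.

\begin{thm}\label{sums}
Let $A,B\subset(0,1)$ be nonempty compact sets of irrationals with $T(A)\subset A$ and $T(B)\subset B$. Let $f$ be a $C^2$ function near $A\times B$, neither of whose partial derivatives vanishes anywhere. Then
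$$
\dim f(A\times B)=\min\{1,\dim A+\dim B\}.
$$
In particular this is the dimension of each of $A+B$, $A-B$ and $A\cdot B$.
\end{thm}

The same statement for the map $x\mapsto 10x \bmod 1$ is false, as one sees by letting $A=B$ consist of the numbers with digits $0$ and $1$.

Both theorems will be deduced from a statement about geodesic flows. Let $G=\SL_2(\R)$, let $\Gamma$ be a lattice in $G$, and let $X=G/\Gamma$. Put
$$
g_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad
u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\quad
v_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\quad
w=\begin{pmatrix}0&1\\-1&0\end{pmatrix},
$$
and $F=\{g_t\}$, $H^+=\{u_s\}$, $H^-=\{v_s\}$. The two endpoints of the geodesic through $g=(g_{ij})\in G$ are recorded by
$$
\xi^+(g)=g_{12}/g_{11},\qquad \xi^-(g)=g_{22}/g_{21}=\xi^+(wg).
$$
By an \emph{ergodic measure} we mean an $F$-invariant ergodic probability measure $\mu$ on $X$. We denote by $h(\mu)\in[0,1]$ its entropy with respect to $g_1$, and by $\tilde\mu$ its lift to a right $\Gamma$-invariant measure on $G$.

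\begin{thm}\label{dyn}
Let $f$ be a $C^2$ function on an open set $W\subset\R^2$, neither of whose partial derivatives vanishes anywhere, and let $Z\subset \R$ be a Borel set.
\begin{itemize}
\item[(a)] If $\mu$ is an ergodic measure on $G/\Gamma$ and $\dim Z<\min\{1,2h(\mu)\}$, then
$$
\tilde\mu\big\{g:\big(\xi^+(g),\xi^-(g)\big)\in f^{-1}(Z)\big\}=0 .
$$
\item[(b)] If $\mu,\mu'$ are ergodic measures on $G/\Gamma$, $G/\Gamma'$, where $\Gamma,\Gamma'$ are lattices, and $\dim Z<\min\{1,h(\mu)+h(\mu')\}$, then
$$
(\tilde\mu\times\tilde\mu')\big\{(g,g'):\big(\xi^+(g),\xi^+(g')\big)\in f^{-1}(Z)\big\}=0 .
$$
\end{itemize}
\end{thm}

Both thresholds are sharp for every measure, by Lemma \ref{cover}(a) below.

Let us compare this with earlier work. For regular Cantor sets, that is, in the Markov case, Theorem \ref{sums} is contained in Moreira's dimension formula \cite{Mo2}, which underlies his work on the Markov and Lagrange spectra \cite{Mo1}. Versions for measures in nonlinear systems are known for Gibbs measures \cite{HS} and for quasi-Bernoulli measures \cite{BKPW}; see \cite{Py, ARW} for recent results on self-conformal measures. The authors of \cite{BKPW} point out that their theorem does not easily extend to ergodic measures. General ergodic measures have been treated for linear systems under arithmetic hypotheses \cite{HS, JR}. Ledrappier and Lindenstrauss \cite{LL} proved that the projection of an ergodic measure to the surface preserves dimension. There the target is two-dimensional, and motion along a geodesic supplies a family of projections to average over. No such family is present in Theorem \ref{dyn}.

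The closure of a single orbit may contain no periodic point, and its ergodic measures need not be weakly mixing (compare \cite{QS}). This is the main difficulty. At a small scale, $f$ is nearly linear and $\mu$ is nearly a product, so one is projecting a planar measure in some direction. When the flow has eigenfunctions, this direction is tied to their phases. Since the two factors are magnified at the same rate, passing to smaller scales does not move the direction, and it might remain exceptional forever. The new step, Proposition \ref{spread}, rules this out. Eigenfunctions are constant along both families of horocycles, and a long zigzag of horocyclic arcs produces a displacement along the flow which is a sum of many nearly independent terms. Its distribution therefore has dimension close to one, while the exceptional directions have smaller dimension.

Several ingredients are adapted from earlier work: local entropy averages from \cite{HS}, the approximate product structure of hyperbolic measures from \cite{BPS}, and the use of the Berry--Esseen theorem for entropy of convolutions from \cite{Ho}. The idea of exploiting the non-commutation of invariant foliations is familiar from \cite{Do, EK}.

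\smallskip
\emph{Organization of the paper.} In \S\ref{reduction} we derive Theorems \ref{values} and \ref{sums} and Corollary \ref{spectrum} from Theorem \ref{dyn}. In \S\ref{averages} we bound from below the dimension of a smooth function of nearly independent random variables. This bound is used twice: in \S\ref{paths} to prove Proposition \ref{spread}, and in \S\ref{completion} to prove Theorem \ref{dyn}.

\section{Entropy and values of quadratic forms}\label{reduction}

Let $\mu$ be an ergodic measure on $X$ and $h=h(\mu)$. We recall the properties of its leafwise measures along $H^+$; see \cite[\S\S6--7]{EL}, and in particular Theorem 7.6 there for (L4). These are Radon measures $\mu_x$ on $\R$, defined for almost every $x$, measurable in $x$, and normalized by $\mu_x([-1,1])=1$.

\begin{itemize}
\item[(L1)] If $O\subset G$ is a small open box, the conditional measure of $\tilde\mu|_O$ on $H^+g$, in the parametrization $s\mapsto u_sg$, is proportional to a restriction of $\mu_{g\Gamma}$.
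\item[(L2)] There is a measurable partition $\zeta^+$ of $X$ whose atom through almost every $x$ is $\{u_sx:s\in I_x\}$, with $I_x$ a bounded neighborhood of $0$. The conditional measure on this atom is proportional to $\mu_x|_{I_x}$.
\item[(L3)] For each $t$ and almost every $x$, the measure $\mu_{g_tx}$ is proportional to the image of $\mu_x$ under $s\mapsto e^ts$.
\item[(L4)] For almost every $x$, the measure $\mu_x$ has local dimension $h$ at $0$ and at $\mu_x$-almost every point.
\end{itemize}

Since $wg_tw^{-1}=g_{-t}$, the measure $w_*\mu$ is also ergodic, with entropy $h$. Passing to $w_*\mu$ turns each statement about $H^+$ and $\xi^+$ into one about $H^-$ and $\xi^-$. From (L1) and (L4) we get, for Borel sets $Z$,
\begin{equation}\label{lower}
\tilde\mu\{g:\xi^+(g)\in Z\}>0\quad\Longrightarrow\quad\dim Z\ge h .
\end{equation}

The next lemma gives the opposite bounds. For a compact $F$-invariant set $Y\subset X$, let $h(Y)$ be the topological entropy of $g_1$ on $Y$. By the variational principle, it is the supremum of $h(\mu)$ over the ergodic measures on $Y$. Fix a countable base $\mathcal U$ for the topology of $X$ which is closed under finite unions.

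\begin{lem}\label{cover}
\begin{itemize}
\item[(a)] There is a set of packing dimension at most $h(\mu)$ which contains $\xi^+(g)$ for $\tilde\mu$-almost every $g$.
\item[(b)] If $Y$ is compact and $F$-invariant and $s>h(Y)$, then there is $U\in\mathcal U$ containing $Y$ such that
$$
\dimP\{\xi^+(g): g_tg\Gamma\in U\text{ for all large }t\}\le s .
$$
\end{itemize}
\end{lem}

\begin{proof}
Use a right-invariant Riemannian metric on $G$. Given a compact set $K\subset X$, choose a small $\vre_0>0$ such that $\dist(g,g')=\dist(g\Gamma,g'\Gamma)$ whenever $g\Gamma\in K$ and $\dist(g,g')\le\vre_0$. The function $\xi^+$ is left $H^-F$-invariant, and an element near the identity lies in $H^-Fu_r$ with $|r|\le1$. Hence
\begin{equation}\label{shadow}
\dist(g_tg,g_tg')\le\vre_0\quad\Longrightarrow\quad \xi^+(g')=\xi^+(u_rg)\ \text{ for some }|r|\le e^{-t}.
\end{equation}

(a) We use Ma\~n\'e's partition \cite{Mn}. Take $K$ of positive measure and $t_0>0$ such that $a=g_{t_0}$ is ergodic; all but countably many $t_0$ will do. Let $L>1$ be a Lipschitz constant for $a$, and let $K_j$ be the set of points of $K$ whose first return time to $K$ is $j$. Split each $K_j$ into $O(L^{3j})$ cells of diameter at most $\vre_0L^{-j}$, and add the cell $X\smallsetminus K$. This partition has finite entropy, because $\sum j\mu(K_j)=1$.

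Suppose that $g,g'$ are $\vre_0$-close lifts of points of $K$ with the same itinerary of length $n$. By induction over the returns to $K$, we have $\dist(a^ng,a^ng')\le\vre_0$. Let $\vre>0$. By the Shannon--McMillan--Breiman theorem, almost all of $K$ is a countable union of sets each of which has at most $e^{(h+\vre)t_0n}$ itineraries of length $n$, for all large $n$. By \eqref{shadow}, the lifts of such a set lying in a ball of diameter $\vre_0$ are sent by $\xi^+$ to a subset of the projective line of upper box dimension at most $h+\vre$. Almost every orbit visits $K$, and $\xi^+$ is $F$-invariant. Letting $\vre\to0$ along a sequence proves (a).

(b) Let $K$ be the closed $1$-neighborhood of $Y$. For a large $t_1$, we can cover $Y$ by at most $e^{st_1}$ open sets meeting $Y$, whose images under $g_t$ have diameter less than $\vre_0/2$ for $0\le t\le t_1$. Choose $U\in\mathcal U$ containing $Y$ and contained in their union. If two $\vre_0$-close lifts visit the same members of the cover at the times $0,t_1,\dots,(n-1)t_1$, then they remain $\vre_0$-close until time $nt_1$. Now apply \eqref{shadow} as before.
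\end{proof}

For the rest of this section, $\Gamma=\SL_2(\Z)$, and $g\Gamma$ is identified with the lattice $g\Z^2$. For $A$ as in Theorem \ref{sums}, let $Y_A$ be the set of all limits of sequences $g_{t_k}u_{\alpha_k}\Z^2$ with $\alpha_k\in A$ and $t_k\to\infty$. For badly approximable $\alpha$, let $Y_\alpha$ be the set of limit points of $g_tu_\alpha\Z^2$ as $t\to\infty$.

\begin{lem}\label{coding}
The sets $Y_A$ and $Y_\alpha$ are compact and $F$-invariant. Every point of $Y_A$ has a lift $g$ with $\xi^+(g)\in A\cup(-A)$, and
$$
h(Y_A)=\dim A=\dimP A,\qquad h(Y_\alpha)=d(\alpha).
$$
\end{lem}

\begin{proof}
The partial quotients of the points of $A$ are uniformly bounded. Let $p_n/q_n$ be the convergents of $\alpha\in A$, and put $\vv_n=(q_n\alpha-p_n,q_n)$. Then $\vv_{n-1},\vv_n$ is a basis of $u_\alpha\Z^2$, and the first coordinate of $\vv_n$ divided by that of $\vv_{n-1}$ is $-T^n\alpha$. If $q_{n-1}\le e^{t/2}\le q_n$, the vectors $g_t\vv_{n-1}$ and $g_t\vv_n$ are uniformly bounded. So $g_tu_\alpha\Z^2$ has a lift $g$ in a fixed compact set with $\xi^+(g)=\pm T^n\alpha$. Passing to limits gives compactness and the assertion about lifts. Invariance is clear.

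Now $h(Y_A)\le\dim A$ by \eqref{lower}, and $\dimP A\le h(Y_A)$ by Lemma \ref{cover}(b). Finally, let $A$ be the closure of the $T$-orbit of $\alpha \bmod 1$. Then $Y_\alpha\subset Y_A$, so $h(Y_\alpha)\le d(\alpha)$. By the first paragraph, every limit point of this $T$-orbit equals $\pm\xi^+(g)$ for some $g$ with $g\Gamma\in Y_\alpha$. Lemma \ref{cover}(b) then gives $d(\alpha)\le h(Y_\alpha)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{values} assuming Theorem \ref{dyn}]
Let $\LL(\alpha)$ be the set of finite limit points of $q(q\alpha-p)$, where $p\in\Z$, $q\in\N$ and $q\to\infty$. Along a sequence of distinct integer vectors on which $Q$ is bounded, the ratio $p/q$ can accumulate only at $\alpha$ and $\beta$. Consequently
$$
\overline{Q(\Z^2)}=Q(\Z^2)\ \cup\ c(\beta-\alpha)\LL(\alpha)\ \cup\ c(\alpha-\beta)\LL(\beta).
$$
It is therefore enough to show that both dimensions of $\LL(\alpha)$ equal $\min\{1,2d(\alpha)\}$. If $\alpha$ is rational, then $\LL(\alpha)=\{0\}$. If $\alpha$ is irrational and not badly approximable, then $q(q\alpha-p)$ takes arbitrarily small nonzero values. Multiplying $(p,q)$ by integers, we see that $\LL(\alpha)$ contains a half-line.

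Let $\alpha$ be badly approximable. The lattices in $Y_\alpha$ have bounded $F$-orbits, so they have no nonzero vectors on the axes. The product of the coordinates of a vector is $F$-invariant, and $g_t$ sends $(q\alpha-p,q)$ to $(q(q\alpha-p),1)$ when $e^{t/2}=q$. It follows that $\LL(\alpha)$ is the set of products of coordinates of nonzero vectors of lattices in $Y_\alpha$ (compare \cite[Proposition 2.1]{KW}). Every such vector is a multiple of the first column of some lift $g$, and $g_{11}g_{21}=1/(\xi^-(g)-\xi^+(g))$. Thus
$$
\LL(\alpha)=\left\{\frac{j^2}{\xi^-(g)-\xi^+(g)}:\ j\in\N,\ g\Gamma\in Y_\alpha\right\}.
$$
Lemma \ref{cover}(b), applied to $Y_\alpha$ and $wY_\alpha$, gives $\dimP\LL(\alpha)\le2h(Y_\alpha)$. Theorem \ref{dyn}(a), with $f(y,y')=y'-y$, gives $\dim\LL(\alpha)\ge\min\{1,2h(\mu)\}$ for every ergodic $\mu$ on $Y_\alpha$. The variational principle and Lemma \ref{coding} finish the proof.
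\end{proof}

\begin{proof}[Proof of Corollary \ref{spectrum}]
Let $E=\{\alpha:d(\alpha)\le s/2\}$. The set in question is $E\times E$ with the diagonal removed. Since $\mathcal U$ is countable, Lemmas \ref{cover}(b) and \ref{coding} give $\dimP E\le s/2$. For a finite set $I\subset\N$, let $E_I$ be the set of numbers in $(0,1)$ with all partial quotients in $I$. If $\dim E_I\le s/2$, then $E_I\subset E$. The numbers $\dim E_I$ are dense in $[0,1]$ by \cite{KZ}, so $\dim E= s/2$. Hence $\dim(E\times E)=s$, and removing the diagonal does not change this.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sums} assuming Theorem \ref{dyn}]
The upper bound holds because Hausdorff and packing dimensions agree for $A$ and for $B$. Let $\mu,\mu'$ be ergodic measures on $Y_A,Y_B$. By Lemma \ref{coding}, for a suitable choice of signs the set of $(g,g')$ with $(\pm\xi^+(g),\pm\xi^+(g'))\in A\times B$ has positive measure. Theorem \ref{dyn}(b), applied to $f(\pm y,\pm y')$, gives $\dim f(A\times B)\ge\min\{1,h(\mu)+h(\mu')\}$. Now take the supremum over $\mu$ and $\mu'$.
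\end{proof}

\section{Local entropy averages}\label{averages}

Let $\D_n$, $n\in\Z$, be the partition of $\R^\ell$ into dyadic cubes of side $2^{-n}$, and let $\D_n(y)$ be the cube containing $y$. We write $\rho_C$ for a measure $\rho$ conditioned on a set $C$, and $\|\rho-\rho'\|_n$ for the total variation distance between the distributions induced on $\D_n$. Entropies $H(\rho,\D_n)$ of partitions are taken in base $2$. We use three standard facts about measures on $\R$:
\begin{itemize}
\item the conditional entropy $H(\rho,\D_{n'}|\D_n)$ is concave in $\rho$;
\item a translation changes $H(\rho,\D_n)$ by at most $1$;
\item moving each point by at most $2^{-n}$ changes $H(\rho,\D_n)$ by at most $\log_23$.
\end{itemize}

Call a random vector $\xi=(\xi_1,\dots,\xi_\ell)$ \emph{almost independent} if there are numbers $h_i$ and $\sigma$-algebras $\mathcal A_i$ with the following properties.
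\begin{itemize}
\item[(I1)] The variables $\xi_1,\dots,\xi_{i-1}$ are $\mathcal A_i$-measurable.
\item[(I2)] Almost surely, the conditional law $\nu_i$ of $\xi_i$ given $\mathcal A_i$ has local dimension $h_i$ at the point $\xi_i$.
\item[(I3)] Almost surely, $\xi_i$ belongs to a fixed set of packing dimension at most $h_i$.
\end{itemize}
In this situation, let $\theta$ be the law of $\xi$, and define the random product measures
$$
\pi_n=(\nu_1)_{\D_n(\xi_1)}\times\dots\times(\nu_\ell)_{\D_n(\xi_\ell)} .
$$

\begin{lem}\label{product}
For every $m\in\N$, almost surely
$$
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\big\|\theta_{\D_n(\xi)}-\pi_n\big\|_{n+m}=0 .
$$
\end{lem}

\begin{proof}
We start with an observation about two probability measures $\rho,\rho'$. For $\rho$-almost every $y$ satisfying $\rho'(\D_n(y))\ge2^{-o(n)}\rho(\D_n(y))$, we claim that
\begin{equation}\label{close}
\frac1N\sum_{n=1}^N\big\|\rho_{\D_n(y)}-\rho'_{\D_n(y)}\big\|_{n+m}\longrightarrow0 .
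\end{equation}
To see this, put $b_n(y)=\sum_{C\in\D_{n+m}}\big(\rho_{\D_n(y)}(C)\,\rho'_{\D_n(y)}(C)\big)^{1/2}\le1$. Fix $r$, and let $n_k=r+km$. The sequence
$$
\left(\frac{\rho'(\D_{n_k}(y))}{\rho(\D_{n_k}(y))}\right)^{1/2}\ \prod_{j<k}b_{n_j}(y)^{-1},
$$
defined to be zero once the numerator vanishes, is a nonnegative supermartingale for $\rho$. So it is bounded almost everywhere. At the points under consideration this gives $\prod_{j<k}b_{n_j}\ge2^{-o(k)}$, whence $\sum_{j<k}(1-b_{n_j})=o(k)$. The $n$th term of \eqref{close} is at most $\sqrt{2(1-b_n)}$, and the claim follows.

Let $\lambda_i$ be the law of $\xi_i$. Suppose a set meets at most $2^{(h_i+\vre)n}$ intervals of $\D_n$. Those among them of mass less than $2^{-(h_i+2\vre)n}$ have total mass at most $2^{-\vre n}$. So (I3), the Borel--Cantelli lemma and (I2) show that almost surely
\begin{equation}\label{compare}
\lambda_i(\D_n(\xi_i))\ge2^{-h_in-o(n)}\ge2^{-o(n)}\nu_i(\D_n(\xi_i)).
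\end{equation}
Thus \eqref{close} holds almost surely for the pair $(\nu_i,\lambda_i)$ at the point $\xi_i$.

Next write $\theta(\D_n(\xi))=\prod_ip_{i,n}$, where $p_{i,n}$ is the conditional probability of the interval $\D_n(\xi_i)$ given the intervals $\D_n(\xi_j)$, $j<i$. Conditioning on $\mathcal A_i$ and using (I1), we see that $p_{i,n}/\nu_i(\D_n(\xi_i))$ has expectation at most $1$. Hence this ratio is almost surely less than $n^2$ for large $n$. Together with \eqref{compare}, this shows that \eqref{close} holds almost surely for the pair $(\theta,\lambda_1\times\dots\times\lambda_\ell)$ at $\xi$. The triangle inequality completes the proof.
\end{proof}

Let $\Phi$ be a real $C^1$ function on an open set $O\subset\R^\ell$. When $\xi\in O$, let $\rho_n$ be the image of $\pi_n$ under the map
\begin{equation}\label{rho}
y\mapsto 2^n\,\nabla\Phi(\xi)\cdot(y-\xi).
\end{equation}
Thus $\rho_n$ is the law of a sum of $\ell$ independent variables.

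\begin{prop}\label{criterion}
Let $\xi$ be almost independent and $\beta>0$. Let $E$ be an event on which $\xi\in O$ and
\begin{equation}\label{hyp}
\liminf_{N\to\infty}\frac1N\sum_{n=1}^NH(\rho_n,\D_{p+q}|\D_p)\ge\beta q+10
\end{equation}
for some $p\in\Z$ and $q\in\N$, which may depend on the sample point. Then $\PP\big(E\cap\{\Phi(\xi)\in Z\}\big)=0$ for every Borel set $Z$ with $\dim Z<\beta$.
\end{prop}

\begin{proof}
Suppose not. Pass to a subevent $E'$ of positive probability on which $\Phi(\xi)\in Z$, the integers $p,q$ are constant, and $\xi$ lies in a compact subset of $O$. Choose $m$ so that on $E'$, for all large $n$,
\begin{equation}\label{linear}
\big|\Phi(y)-\Phi(\xi)-\nabla\Phi(\xi)\cdot(y'-\xi)\big|\le2^{-(n+p+q)}
\end{equation}
whenever $y,y'\in\D_n(\xi)$ lie in the same cube of $\D_{n+m}$. By Egorov's theorem, we may assume that the convergence in Lemma \ref{product} is uniform on $E'$. We may also assume that on $E'$ the averages in \eqref{hyp} exceed $\beta q+9$ from some fixed $N$ on.

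Fix $\beta'$ with $\dim Z<\beta'<\beta$. We can cover $Z$ by dyadic intervals $I$ of arbitrarily high generations with $\sum|I|^{\beta'}\le1$. Since $\sum N^{-2}$ converges, there are arbitrarily large $N$ for which the part $E''$ of $E'$ where $\Phi(\xi)$ lies in a covering interval of generation $N$ has probability at least $N^{-2}$. Let $\PP'$ be $\PP$ conditioned on $E''$, and let $\theta'$ be the law of $\xi$ under $\PP'$. Then
\begin{equation}\label{small}
H(\Phi_*\theta',\D_N)\le\beta'N .
\end{equation}
On the other hand, the chain rule and concavity give
\begin{equation}\label{chain}
qH(\Phi_*\theta',\D_N)\ge\sum_{n=1}^N\int H\big(\Phi_*\theta'_{\D_n(\xi)},\D_{n+p+q}\,|\,\D_{n+p}\big)\,d\PP'-O(1).
\end{equation}

Since $\theta'\le N^2\theta$, the relative entropy of $\theta'$ with respect to $\theta$ is $O(\log N)$. By the chain rule for relative entropy, the expected relative entropies of $\theta'_{\D_n(\xi)}$ with respect to $\theta_{\D_n(\xi)}$ on $\D_{n+m}$ add up to $O(m\log N)$. Pinsker's inequality and Lemma \ref{product} now yield
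$$
\sum_{n=1}^N\int\delta_n\,d\PP'=o(N),\qquad\text{where }\ \delta_n=\big\|\theta'_{\D_n(\xi)}-\pi_n\big\|_{n+m}.
$$
Couple $\theta'_{\D_n(\xi)}$ with $\pi_n$ so that the two samples lie in the same cube of $\D_{n+m}$ with probability $1-\delta_n$. The images of $\D_n(\xi)$ under $\Phi$ and under its linearization meet only boundedly many intervals of $\D_{n+p+q}$. So by \eqref{linear}, for large $n$ the integrand in \eqref{chain} differs from $H(\rho_n,\D_{p+q}|\D_p)$ by at most $2(1+\log_23)<6$, plus a bounded error which tends to zero with $\delta_n$. The right side of \eqref{chain} is therefore at least $(\beta q+3)N-o(N)$. This contradicts \eqref{small}.
\end{proof}

Adding a constant vector to $\xi$ preserves almost independence. By Fubini's theorem, this vector can be chosen so that every $\xi_i$ is almost surely normal in base $2$. In both applications we make such a translation, and translate $\Phi$ accordingly, without changing notation.

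It remains to relate the factors of $\pi_n$ to the flow. Fix $t_0\in[\frac12\log2,\log2]$ such that $a=g_{t_0}$ acts ergodically with respect to each of the (at most two) ergodic measures under consideration. Let $\M$ be the compact space of probability measures on $[-1,1]$, and put
$$
\sigma(x)=\mu_x|_{[-1,1]}\in\M .
$$
Given $R\ge1$, let $k_R$ be the least integer with $2^{k_R}>R$, and put
\begin{equation}\label{times}
j(n)=\left\lfloor\frac{(n-k_R)\log2}{t_0}\right\rfloor,\qquad \varrho_n=e^{-j(n)t_0}.
\end{equation}
Then $j(n)$ is strictly increasing, $j(n)\le2n$, and $2^{k_R}\le2^n\varrho_n<2^{k_R+1}$.

\begin{lem}\label{scenery}
Given $\vre>0$ and $R\ge1$, there is $c>0$ such that the following holds for $\mu$-almost every $x$. Let $\chi$ be a M\"obius map such that $R^{-1}\le|\chi'(0)|\le R$ and $y=\chi(0)$ is normal in base $2$. Let $\nu$ be proportional to $\chi_*\mu_x$ near $y$. Then for all $n$ outside a set of upper density at most $\vre$:
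\begin{itemize}
\item[(a)] $\nu_{\D_n(y)}$ is the image under $s\mapsto\chi(\varrho_ns)$ of a probability measure which is at most $c^{-1}\sigma(a^{j(n)}x)$;
\item[(b)] if $h(\mu)>0$, the variance of $\nu_{\D_n(y)}$ is at least $c\,4^{-n}$.
\end{itemize}
\end{lem}

\begin{proof}
For large $n$, the interval $I_n=\varrho_n^{-1}\chi^{-1}(\D_n(y))$ lies in $[-1,1]$. By (L3), $\nu_{\D_n(y)}$ is then the image of $\sigma(a^{j(n)}x)$ conditioned on $I_n$. By normality, $I_n$ contains an interval $I=(-b,b)$, with $b>0$ depending only on $\vre$ and $R$, for all $n$ outside a set of upper density at most $\vre/2$.

By (L4), the function $\sigma(x)(I)$ is positive almost everywhere. If $h(\mu)>0$, so is $\int_I\int_I|s-s'|^2\,d\sigma(x)(s)\,d\sigma(x)(s')$. These functions are thus bounded below by a positive constant outside a set of measure at most $\vre/4$. By Birkhoff's theorem, the $n$ for which $a^{j(n)}x$ lies in that set have upper density at most $\vre/2$. For the remaining large $n$, the two lower bounds give (a) and (b) respectively.
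\end{proof}

\section{Horocyclic paths and the flow direction}\label{paths}

Say that a map defined on $X$ is \emph{horocyclically constant} if there is a set of full $\mu$-measure on which it takes the same value at $x$ and $x'$ whenever $x'\in H^+x\cup H^-x$. Such a map need not be constant, since eigenfunctions of the flow have this property. The next proposition shows that its level sets nevertheless have full dimension in the direction of the flow.

\begin{prop}\label{spread}
Let $\mu$ be an ergodic measure with $h(\mu)>0$, and let $\beta<1$. Let $B\subset X\times\R$ be a Borel set whose sections $B_x$ satisfy $\dim B_x\le\beta$ almost everywhere, and suppose that $x\mapsto B_x$ is horocyclically constant. Let $\varphi$ be a real $C^1$ function on an open set $O\subset X$, with nowhere vanishing derivative along $F$. Then $\varphi(x)\notin B_x$ for $\mu$-almost every $x\in O$.
\end{prop}

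\begin{proof}
Suppose that $S=\{x\in O:\varphi(x)\in B_x\}$ has measure $\eta>0$. Fix $\vre>0$ with $\beta<1-2\vre$. We shall choose a large odd integer $K=2k+1$, and then a large $t>0$.

\smallskip
\emph{Step 1: a random path.} Let $\zeta^+$ be the partition in (L2), and let $\zeta^-$ be its analogue for $H^-$. Choose $x_0$ with law $\mu$. For $i=1,\dots,K$, choose
$$
x_{2i-1}=u_{s_i}x_{2i-2},\qquad x_{2i}=v_{r_i}x_{2i-1}
$$
according to the conditional measure of $\mu$ on the atom of $g_{-t}\zeta^+$ through $x_{2i-2}$, and on the atom of $g_t\zeta^-$ through $x_{2i-1}$, respectively. Every $x_j$ has law $\mu$. Hence
\begin{equation}\label{same}
B_{x_{2K}}=B_{x_0}\quad\text{almost surely.}
\end{equation}
By the $F$-invariance of $\mu$, the laws of $e^ts_i$ and of $e^tr_i$ depend neither on $i$ nor on $t$. The leafwise measures have no atoms, so $r_i\ne0$ almost surely. Choose $\Lambda$, independently of $K$ and $t$, so that
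\begin{equation}\label{step}
\Lambda^{-1}\le e^t|r_i|\le\Lambda
\end{equation}
holds with probability at least $1-\eta/8$. By Markov's inequality, with probability at least $1-\eta/2$ it holds for at least three quarters of the indices $i\le2k$.

\smallskip
\emph{Step 2: coordinates.} Write $x_j=\gamma_jx_0$, where $\gamma_j\in G$ is the product of the first $j$ steps. Left multiplication by $u_s$ preserves the second row of a matrix, and left multiplication by $v_r$ preserves the first. So almost surely we can write
$$
\gamma_{2i-1}=\begin{pmatrix}A_i&A_iy_i\\D_{i-1}z_{i-1}&D_{i-1}\end{pmatrix},\qquad
\gamma_{2i}=\begin{pmatrix}A_i&A_iy_i\\D_iz_i&D_i\end{pmatrix},
$$
with $D_0=1$ and $z_0=0$.

For almost every $x_0$, the vector $\xi=(y_1,z_1,\dots,y_K,z_K)$ is almost independent under the law conditioned on $x_0$, with all $h_i$ equal to $h(\mu)$. Indeed, attach to each coordinate the $\sigma$-algebra generated by the preceding steps, so that (I1) holds. Near $y_i$, the conditional law of $y_i$ is proportional to the image of $\mu_{x_{2i-1}}$ under the M\"obius map
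\begin{equation}\label{chi}
\chi(s)=\xi^+(u_s\gamma_{2i-1}),\qquad\text{for which }\ \chi'(0)=A_i^{-2}.
\end{equation}
So (I2) follows from (L4). If $\tilde x_0$ is a fixed lift of $x_0$, then $y_i=\xi^+(\gamma_{2i-1})$ is a fixed M\"obius function of $\xi^+(\gamma_{2i-1}\tilde x_0)$, and $\gamma_{2i-1}\tilde x_0$ is a lift of $x_{2i-1}$. So (I3) follows from Lemma \ref{cover}(a). The coordinates $z_i=1/\xi^-(\gamma_{2i})$ are treated in the same way.

Once $K$ is fixed, we take $t$ so large that with probability at least $1-\eta/4$ all the $\gamma_j$ are close to the identity. In particular, we require $\frac12\le A_i^2\le2$ and $|y_i|,|z_i|<1$. Let $E$ be the event that this happens, that \eqref{step} holds for at least three quarters of the $i\le2k$, and that $x_{2K}\in S$. Then $\PP(E)\ge\eta/4$.

Taking determinants, we get $A_iD_{i-1}(1-y_iz_{i-1})=1=A_iD_i(1-y_iz_i)$. Hence on $E$,
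$$
\tau:=\log D_K=\sum_{i=1}^K\log\frac{1-y_iz_{i-1}}{1-y_iz_i}.
$$
The relation $\gamma_{2i}=v_{r_i}\gamma_{2i-1}$ gives $D_{i-1}D_i(z_i-z_{i-1})=r_i$, and so
$$
\frac{\partial\tau}{\partial y_i}=\frac{z_i-z_{i-1}}{(1-y_iz_{i-1})(1-y_iz_i)}=A_i^2r_i .
$$
The matrix $\gamma_{2K}$ is a smooth function of $(y_K,z_K,\tau)$, and increasing $\tau$ by $\delta$ multiplies it on the left by $g_{-2\delta}$. Therefore, for fixed $x_0$, we have $\varphi(x_{2K})=\Phi(\xi)$ on $E$, where $\Phi$ is a $C^1$ function on an open subset of $\R^{2K}$, and
\begin{equation}\label{gradient}
\frac{\partial\Phi}{\partial y_i}(\xi)=\kappa A_i^2r_i\qquad(1\le i\le2k).
\end{equation}
Here $\kappa\neq0$ is $-2$ times the derivative of $\varphi$ along $F$ at $x_{2K}$. It does not depend on $i$.

\smallskip
\emph{Step 3: entropy.} Fix a typical sample point in $E$, and put $\lambda=|\kappa|e^{-t}$. Apply Lemma \ref{scenery}(b) to the maps \eqref{chi}, with parameters $\vre/4$ and $R=2$. The resulting constant $c$ is independent of $K$ and $t$. For all $n$ outside a set of upper density at most $\vre$, the variance bound holds for at least three quarters of the $i\le2k$. For such an $n$ there are $k$ indices $i\le 2k$ satisfying both the variance bound and \eqref{step}.

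The measure $\rho_n$ defined by \eqref{rho} is the law of a sum of $2K$ independent variables. Let $\rho$ be the law of the sum of the $k$ terms which come from the coordinates $y_i$ just selected. By \eqref{gradient}, each of these terms is at most $2\Lambda\lambda$ in absolute value and has variance at least $c\lambda^2/(4\Lambda^2)$. Define integers $q$ and $p$ by
$$
2^q\le\sqrt k<2^{q+1},\qquad 2^{-p-q}\le\lambda<2^{1-p-q}.
$$
In the rest of the proof, implied constants depend only on $c$ and $\Lambda$.

By the Berry--Esseen theorem, $\rho$ gives mass $O(k^{-1/2})$ to every interval of length $\lambda$. Hence $H(\rho,\D_{p+q})\ge q-O(1)$. The variance of $\rho$ is $O(k\lambda^2)=O(4^{-p})$, so $H(\rho,\D_p)=O(1)$. Both estimates also hold for every translate of $\rho$. Since $\rho_n$ is a mixture of such translates, concavity gives
$$
H(\rho_n,\D_{p+q}|\D_p)\ge q-O(1).
$$
The left side of \eqref{hyp} is therefore at least $(1-\vre)q-O(1)$. We choose $k$ so large that this exceeds $(1-2\vre)q+10$.

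Now apply Proposition \ref{criterion}, conditionally on $x_0$, with exponent $1-2\vre$ and $Z=B_{x_0}$. It shows that $\varphi(x_{2K})\notin B_{x_0}$ almost surely on $E$. But on $E$ we have $x_{2K}\in S$, so $\varphi(x_{2K})\in B_{x_0}$ by \eqref{same}. This contradicts $\PP(E)>0$.
\end{proof}

\section{Completion of the proof: avoiding exceptional slopes}\label{completion}

We prove the two parts of Theorem \ref{dyn} together. In case (a), put $\Gamma'=\Gamma$, $\mu'=w_*\mu$ and $g'=wg$. In case (b), the elements $g$ and $g'$ are independent. In both cases, write
$$
x=g\Gamma,\quad x'=g'\Gamma',\quad \xi=\big(\xi^+(g),\xi^+(g')\big),\quad\delta=h(\mu)+h(\mu').
$$
There is nothing to prove if $\delta=0$, so by symmetry we may assume that $h(\mu)>0$. Let $\sigma$ and $\sigma'$ be the maps to $\M$ associated with $\mu$ and $\mu'$. We first describe the pairs of measures which are seen at successive scales.

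\begin{lem}\label{joining}
Almost everywhere, the weak limit
$$
J=\lim_{N\to\infty}\frac1N\sum_{j=1}^N\boldsymbol\delta_{(\sigma(a^jx),\,\sigma'(a^jx'))}
$$
of averages of point masses on $\M\times\M$ exists. For $J$-almost every $(m,m')$, the measure $m\times m'$ has local dimension $\delta$ at almost every point. The map $x\mapsto J$ is horocyclically constant; in case (b), this holds for almost every fixed $x'$.
\end{lem}

\begin{proof}
It is enough to test against countably many products of continuous functions on $\M$. So we consider the averages of $\psi(a^jx)\psi'(a^jx')$, with $\psi,\psi'$ bounded and measurable.

In case (a) we have $a^jx'=wa^{-j}x$. Bourgain's double recurrence theorem \cite{Bo} states that for bounded $\psi_1,\psi_2$, the averages of $\psi_1(a^jx)\psi_2(a^{-j}x)$ converge almost everywhere. Their limit is measurable with respect to the Kronecker factor \cite{Fu}, that is, it lies in the closed span of the eigenfunctions of $a$. We now use Hopf's argument. For $\psi\in C_c(X)$ and $|z|=1$, the averages of $z^{-j}\psi(a^jx)$ and those of $z^{j}\psi(a^{-j}x)$ converge almost everywhere to the same function, namely the projection of $\psi$ to the $z$-eigenspace. The first limit is constant on $H^-$-orbits, and the second on $H^+$-orbits. So this projection is horocyclically constant. The property passes to linear combinations and to limits almost everywhere, hence to the closed span of the eigenfunctions.

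In case (b), the averages converge to an $(a\times a)$-invariant function by Birkhoff's theorem. Apply the same argument on the product space with $z=1$, and then use Fubini's theorem.

Finally, the mean of $J$ has marginals $\sigma_*\mu$ and $\sigma'_*\mu'$. So the assertion about local dimensions follows from (L4).
\end{proof}

Fix $\beta$ with $0<\beta<\min\{1,\delta\}$, and a continuous function $\omega$ with $1_{[-1,1]}\le\omega\le1_{[-2,2]}$. For $m,m'\in\M$ and $s\in\R$, let $m_s$ be the image of $m\times m'$ under $(y_1,y_2)\mapsto y_1+sy_2$, and put
$$
\Psi_q(m,m',s)=\int\min\Big\{1,\ 2^{\beta q}\int\omega\big(2^q(y-y')\big)\,dm_s(y')\Big\}\,dm_s(y).
$$
This is a continuous function of $(m,m',s)$. It bounds the $m_s$-measure of the union of those intervals of $\D_q$ whose mass exceeds $2^{-\beta q}$. Consequently, every probability measure $\rho\le Cm_s$ satisfies
\begin{equation}\label{psi}
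H(\rho,\D_q)\ge-\int\log_2\big(Cm_s(\D_q(y))\big)\,d\rho(y)\ge\beta q\big(1-C\Psi_q(m,m',s)\big)-\log_2C .
\end{equation}
The following is a form of Kaufman's bound \cite{Ka} on exceptional directions.

\begin{lem}\label{kaufman}
For $J$ as in Lemma \ref{joining}, the Borel set
$$
B(J)=\Big\{s\in\R:\ \liminf_{q\to\infty}\int\Psi_q(m,m',s)\,dJ(m,m')>0\Big\}
$$
has Hausdorff dimension at most $\beta$.
\end{lem}

\begin{proof}
Otherwise, Frostman's lemma gives $\gamma$ with $\beta<\gamma<\min\{1,\delta\}$ and a compactly supported probability measure $\lambda$ on $B(J)$ such that $\lambda(I)=O(|I|^\gamma)$ for all intervals $I$. For nonzero $\Delta=(\Delta_1,\Delta_2)$ we then have
$$
\lambda\{s:|\Delta_1+s\Delta_2|\le2^{1-q}\}=O\big(2^{-\gamma q}\|\Delta\|^{-\gamma}\big).
$$
Indeed, if $|\Delta_2|$ is comparable to $\|\Delta\|$, the set is an interval of length $O(2^{-q}/\|\Delta\|)$. Otherwise it misses the support of $\lambda$, unless $\|\Delta\|=O(2^{-q})$.

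For $J$-almost every pair, the measure $M=m\times m'$ satisfies $\int\|y-y'\|^{-\gamma}dM(y')<\infty$ at $M$-almost every $y\in\R^2$. At such a point $y$, the $\lambda$-average over $s$ of
$$
2^{\beta q}\int\omega\Big(2^q\big(y_1-y_1'+s(y_2-y_2')\big)\Big)\,dM(y')
$$
is $O(2^{(\beta-\gamma)q})$, and so tends to zero. By bounded convergence, $\iint\Psi_q\,dJ\,d\lambda\to0$. Fatou's lemma now gives $\lambda(B(J))=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn}]
Choose $\beta_0$ and $\beta$ with $\dim Z<\beta_0<\beta<\min\{1,\delta\}$. The assertion is local. We may thus restrict $\tilde\mu$, and in case (b) also $\tilde\mu'$, to a small open box which injects into the quotient, in such a way that $\xi\in W$. We normalize to obtain a probability space.

The vector $\xi=(\xi_1,\xi_2)$ is almost independent. To see this, let $\mathcal A_1$ be generated by the coset $H^+g$. Let $\mathcal A_2$ be generated by the coset $H^+g'$, together with $g$ in case (b). In case (a), the coset $H^+wg$ determines the first row of $g$, and hence $\xi_1$. So (I1) holds in both cases. By (L1), near $\xi_1$ and $\xi_2$ the conditional laws are proportional to the images of $\mu_x$ and $\mu'_{x'}$ under the M\"obius maps
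$$
r\mapsto\xi^+(u_rg),\qquad r\mapsto\xi^+(u_rg'),
$$
whose derivatives at $0$ are $\kappa_1=(g_{11})^{-2}$ and $\kappa_2=(g'_{11})^{-2}$. Thus (I2) follows from (L4), and (I3) is Lemma \ref{cover}(a).

Consider the slope
$$
s=\frac{\kappa_2\,\partial_2f(\xi)}{\kappa_1\,\partial_1f(\xi)} .
$$
It is a nowhere vanishing $C^1$ function of $g$, where in case (b) we hold $g'$ fixed. Replacing $g$ by $g_tg$ does not change $\xi$. It multiplies $s$ by $e^{2t}$ in case (a), and by $e^t$ in case (b). So $s$ has nonzero derivative along $F$. By Lemmas \ref{joining} and \ref{kaufman}, Proposition \ref{spread} applies with $\varphi=s$ and $B_x=B(J)$. We conclude that almost surely $s\notin B(J)$, that is,
\begin{equation}\label{good}
\liminf_{q\to\infty}\int\Psi_q(m,m',s)\,dJ(m,m')=0 .
\end{equation}

Fix a typical sample point and a small rational $\vre>0$. Apply Lemma \ref{scenery}(a) to both coordinates, with a common integer $R$ and a common $c$. Let $\rho_n$ be defined by \eqref{rho} with $\Phi=f$, and put $(m,m')=\big(\sigma(a^{j(n)}x),\sigma'(a^{j(n)}x')\big)$. For all $n$ outside a set of upper density at most $2\vre$, the measure $\rho_n$ is obtained from a probability measure $\rho\le c^{-2}m_s$ by multiplying by $2^n\varrho_n\kappa_1\partial_1f(\xi)$ and then moving each point by $O(2^{-n})$. By \eqref{times}, this factor is bounded away from zero and infinity. So for these $n$, once they are large in terms of $q$, inequality \eqref{psi} gives
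$$
H(\rho_n,\D_q|\D_0)\ge\beta q\big(1-c^{-2}\Psi_q(m,m',s)\big)-C_1,
$$
where $C_1$ does not depend on $n$ or $q$. For the other $n$, the left side is nonnegative. Since $j(n)$ is strictly increasing and at most $2n$, and $\Psi_q$ is continuous and nonnegative, we obtain
$$
\liminf_{N\to\infty}\frac1N\sum_{n=1}^NH(\rho_n,\D_q|\D_0)\ge\beta q\Big(1-2\vre-2c^{-2}\int\Psi_q(\cdot,\cdot,s)\,dJ\Big)-C_1 .
$$
Take $\vre$ so small that $\beta(1-3\vre)>\beta_0$. By \eqref{good}, there is then a large $q$ for which the right side exceeds $\beta_0q+10$. Proposition \ref{criterion} shows that $f(\xi)\notin Z$ almost surely, as required.
\end{proof}

\end{document}
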